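\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\A}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{known}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Free power subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a word hyperbolic group. We prove that for a suitable positive integer $n$ the subgroup $G^n$, generated by all $n$-th powers, is free. Thus $G$ has a free normal subgroup with quotient of finite exponent, which answers a question of Olshanskii from the Kourovka Notebook. If $G$ is torsion-free, every sufficiently large $n$ has this property.

The proof has two parts. First we show that the elements of $G$ whose geodesics contain no high powers form a generating set, whose Cayley graph is a quasi-tree. Then we show that a countable group acting on a quasi-tree with large displacement is free.

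As an application, every subgroup of $G$ that is not virtually free has infinite image in one fixed quotient of $G$ of finite exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and let $n$ be a positive integer. The \emph{power subgroup} $G^n$ is generated by the elements $g^n$, $g\in G$. It is the smallest normal subgroup with quotient of exponent dividing $n$. A hyperbolic group is \emph{non-elementary} if it is not virtually cyclic.

When $G$ is free of finite rank at least $2$, the quotient $G/G^n$ is a free Burnside group. P.~Novikov and S.~Adian \cite{NA} proved that it is infinite for large odd $n$, and S.~Ivanov \cite{Iv} and I.~Lys\"enok \cite{Lys} dealt with large even exponents. M.~Gromov \cite{Gr} suggested that all non-elementary hyperbolic groups should behave in the same way. This was confirmed by A.~Olshanskii \cite{Ol} in the torsion-free case, and by Ivanov and Olshanskii \cite{IO} in general.

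\begin{known}[\cite{Ol,IO}]
If $G$ is a non-elementary hyperbolic group, then $G/G^n$ is infinite for every sufficiently large admissible integer $n$.
\end{known}

\begin{rem}\label{rem:adm}
Here is the meaning of the word ``admissible''. Let $k_0$ be the least integer such that $2^{k_0-3}$ exceeds the order of every finite subgroup of $G$. Let $e$ be the least common multiple of the exponents of the holomorphs of these subgroups, and put $q=2^{k_0+6}e$. We call $n$ \emph{admissible} if $q$ divides $n$, or if $G$ is torsion-free and $n$ is odd. For torsion-free $G$ one has $q=2^{10}$.
\end{rem}

This paper is about the kernel $G^n$. In Problem 15.69 of the Kourovka Notebook \cite{Kou}, Olshanskii asked whether every hyperbolic group has a free normal subgroup with quotient of finite exponent.

Two kinds of earlier results point in this direction. T.~Delzant \cite{Del} proved that the normal closure of a suitable high power of one element of a hyperbolic group is free. F.~Dahmani, V.~Guirardel and D.~Osin \cite{DGO} extended this to subgroups generated by very rotating families. In Delzant's theorem the quotient is again hyperbolic, so it is far from being periodic. To reach $G/G^n$ one has to perform infinitely many such steps, and extensions and ascending unions of free groups need not be free.

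Secondly, a subgroup with $r$ generators is free if all conjugates of its non-trivial elements are long enough in terms of $r$. This goes back to Gromov \cite{Gr}; see G.~Arzhantseva \cite{Arz} and I.~Kapovich and R.~Weidmann \cite{KW}. The dependence on $r$ cannot be removed, as deep subgroups of finite index in a surface group show. So this criterion does not decide even whether $G^n$ is locally free.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be a non-elementary hyperbolic group. Then $G^n$ is free for every sufficiently large admissible integer $n$.
\end{thm}

We use only one property of the quotient $G/G^n$: a geodesic representing a non-trivial element of the kernel has to follow a periodic path for many periods. If it does so for $t$ periods, we say that it \emph{contains a $t$-th power} (the exact definition is in Section~\ref{sec:prelim}). It turns out that this alone forces freeness, with no restriction on the rank.

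\begin{thm}\label{thm:crit}
Let $G$ be a non-elementary hyperbolic group with a fixed finite generating set. There is an integer $t$ with the following property. If $N\lhd G$ and every non-trivial element of $N$ is represented by a geodesic containing a $t$-th power, then $N$ is free.
\end{thm}

Theorem~\ref{thm:crit} comes from an action on a \emph{quasi-tree}, that is, on a graph quasi-isometric to a tree. This action exists even when $G$ has property (T), and it detects all elements of infinite order uniformly.

\begin{thm}\label{thm:qt}
Every non-elementary hyperbolic group $G$ has a (usually infinite) generating set $\A$ with the following properties.
\begin{itemize}
\item[(a)] The Cayley graph of $G$ with respect to $\A$ is a quasi-tree.
\item[(b)] There is $\varepsilon>0$ such that $\lim_{j\to\infty}|g^j|_{\A}/j\ge\varepsilon$ for every $g\in G$ of infinite order.
\end{itemize}
\end{thm}

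Actions of hyperbolic groups on quasi-trees were constructed by M.~Bestvina, K.~Bromberg and K.~Fujiwara \cite{BBF}, and Cayley graphs that are quasi-trees by S.~Balasubramanya \cite{Bal}. Those constructions start from a family of lines or cosets with uniformly bounded overlaps. We have to handle all periodic lines at once, and their overlaps are unbounded. The idea of taking as generators all elements that avoid prescribed segments appears in the work of D.~Calegari and Fujiwara \cite{CF}. To recognize a quasi-tree we use the bottleneck criterion of J.~Manning \cite{Man}. We verify it by a counting argument of a type familiar in the theory of power-free words (see, e.g., M.~Rosenfeld \cite{Ros}). The passage from local freeness to freeness follows M.~Takahasi \cite{Tak} and G.~Higman \cite{Hig}.

Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:kou}
Every hyperbolic group $G$ has a free normal subgroup with quotient of finite exponent. Moreover, $G^n$ is free for all sufficiently large $n$ if and only if $G$ is torsion-free.
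\end{cor}

\begin{cor}\label{cor:sub}
For every hyperbolic group $G$ there is a positive integer $n$ such that each subgroup $H\le G$ is either virtually free or has infinite image in $G/G^n$. In the latter case $H/H^n$ is infinite.
\end{cor}

In Corollary~\ref{cor:sub} the subgroup $H$ need not be quasiconvex or finitely generated, and $n$ does not depend on $H$.

\section{Applications}

We first derive the corollaries from Theorem~\ref{thm:main}. The first of them gives a positive answer to Olshanskii's question.

\medskip
\noindent\textbf{Question.} (\cite[15.69]{Kou}) Does every hyperbolic group have a free normal subgroup such that the quotient has finite exponent?

\begin{proof}[Proof of Corollary~\ref{cor:kou}]
If $G$ is elementary, it has a normal subgroup of finite index that is trivial or infinite cyclic. If, in addition, $G$ is torsion-free, then $G$ itself is trivial or infinite cyclic. For non-elementary $G$ the first assertion follows from Theorem~\ref{thm:main}.

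Let $G$ be non-elementary and torsion-free. Choose $n_1\ge 2^{10}$ such that $G^m$ is free for all admissible $m\ge n_1$. Given $n\ge n_1^2$, write $n=2^an'$ with $n'$ odd. One of the numbers $2^a$, $n'$ is at least $n_1$; call it $m$. By Remark~\ref{rem:adm}, $m$ is admissible. Hence $G^n$ is a subgroup of the free group $G^m$, and so it is free.

Conversely, an element of prime order $p$ belongs to $G^n$ whenever $p$ does not divide $n$. For such $n$ the group $G^n$ is not free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
By Corollary~\ref{cor:kou} there is $n$ such that $G^n$ is free. If $H$ has finite image in $G/G^n$, then $H\cap G^n$ is a free subgroup of finite index in $H$. It remains to note that the image of $H$ is a quotient of $H/H^n$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

Fix a non-elementary hyperbolic group $G$ and a finite symmetric generating set $S$. Let $X$ be the Cayley graph and let $d$ be its metric. All paths are edge paths, and all points under consideration are vertices. We put $|u|=d(1,u)$, denote by $[u,v]$ a geodesic from $u$ to $v$, and write $b(r)$ for the number of vertices in a closed ball of radius $r$. The Gromov product is
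\[
(u|v)=\tfrac12\bigl(|u|+|v|-d(u,v)\bigr).
\]
Choose an integer $\delta\ge1$ for which the following standard conditions hold (see \cite[Ch.~III.H]{BH}).
\begin{itemize}
\item[(H1)] Each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on one of the other two sides.
\item[(H2)] $(u|w)\ge\min\{(u|v),(v|w)\}-\delta$ for all $u,v,w$.
\item[(H3)] If $s$ is an integer and $0\le s\le(u|v)$, then the vertices of $[1,u]$ and $[1,v]$ at distance $s$ from $1$ are within $\delta$ of each other.
\end{itemize}
By (H1), each side of a geodesic $(m+1)$-gon lies in the $(m-1)\delta$-neighborhood of the other sides.

Let $Z$ be a word of length $P$ that represents an element of infinite order, and suppose that no shorter word represents a conjugate of this element. A bi-infinite path in $X$ labelled by $\cdots ZZZ\cdots$ will be called a \emph{line of period $P$}. If two vertices $x,y$ are $P$ edges apart along such a line, then left multiplication by $yx^{-1}$ shifts the line along itself by $P$ edges.

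\begin{lem}[{\cite[Lemma 27]{Ol}, \cite[Lemma 12]{IO}}]\label{lem:qg}
There are $\lambda>0$ and $c\ge0$ such that the endpoints of any subpath of length $l$ of any line are at distance at least $\lambda l-c$.
\end{lem}

By the stability of quasigeodesics, there is an integer $\nu$ such that every finite subpath of a line is within Hausdorff distance $\nu$ of every geodesic with the same endpoints. Put $R=\nu+2\delta$.

We say that a geodesic \emph{contains a $t$-th power} if, for some $P$, it has a subpath of length at least $tP$ lying in the $R$-neighborhood of a line of period $P$. Otherwise the geodesic is \emph{$t$-aperiodic}. Subpaths, inverses and translates of $t$-aperiodic geodesics are $t$-aperiodic.

\begin{lem}\label{lem:near}
Suppose that vertices $a,a'$ are within $D$ of a line $\ell$, and that the number $l=d(a,a')-2(D+2\delta+1)$ is non-negative. Then every geodesic $[a,a']$ has a subpath of length at least $l$ in the $R$-neighborhood of $\ell$.
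\end{lem}

\begin{proof}
Choose $x,x'\in\ell$ within $D$ of $a,a'$ respectively. Let $w$ be a vertex of $[a,a']$ at distance more than $D+2\delta$ from both endpoints. Then $w$ is not within $2\delta$ of $[a,x]$ or of $[a',x']$. Hence it is within $2\delta$ of $[x,x']$, and so within $R$ of $\ell$.
\end{proof}

The next statement is all that we need from the theory of Burnside quotients.

\begin{lem}[\cite{Ol,IO}]\label{lem:IO}
There are constants $\Lambda,\beta>0$, depending only on $G$ and $S$, such that the following holds for every sufficiently large admissible $n$. Let $g\in G^n\setminus\{1\}$ and let $p$ be a geodesic from $1$ to $g$. Then some line, of period $P$ say, has a subpath of length at least $\beta nP$ whose endpoints are within $\Lambda$ of $p$.
\end{lem}

This is the fact that aperiodic elements survive in $G/G^n$, on which the proofs of infiniteness in \cite{Ol,IO} rest. For torsion-free $G$ and odd $n$ a sharper version is due to R.~Coulon \cite{Cou}. For the reader's convenience we recall how the statement is read off from \cite{IO}, whose terminology and numbering we use in the next paragraph only. The argument is the one given by A.~Minasyan, Olshanskii and D.~Sonkin in the proof of \cite[Lemma 14]{MOS}.

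The parameters $\Lambda,\alpha,\beta,\theta$ of \cite{IO} are fixed before $n$ and satisfy $\theta>\alpha+3\beta$. Take a reduced disk diagram over the graded presentation of $G/G^n$ whose contour has the same label as $p$. Since $g\ne1$ in $G$, it has cells of positive rank. By Lemma 5.7, one of them has a contiguity subdiagram to the contour of degree at least $\beta$. Among all such subdiagrams choose one, $\Gamma$, of minimal type. Minimality implies that its bonds have rank $0$, so its two side arcs are shorter than $\Lambda$. Suppose that $\Gamma$ contains a cell of positive rank. The degree of contiguity of any such cell is less than $\beta$ to the arc on the contour (by minimality), less than $\alpha$ to the opposite arc (Lemma 3.4), and at most $\beta$ to each side arc (Lemma 6.1). The sum is less than $\theta$, contrary to Lemma 5.7 applied to $\Gamma$. Thus $\Gamma$ is a diagram over $G$. Its image in $X$ provides the required subpath of a line.

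\begin{lem}\label{lem:powers}
For every $t$ and every sufficiently large admissible $n$, each geodesic representing a non-trivial element of $G^n$ contains a $t$-th power.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:IO} and~\ref{lem:qg}, the geodesic has two vertices that are within $\Lambda$ of a line of period $P$ and at distance at least $\lambda\beta nP-c-2\Lambda$ from each other. Since $P\ge1$, Lemma~\ref{lem:near} gives a $t$-th power as soon as $\lambda\beta n\ge t+c+4\Lambda+4\delta+2$.
\end{proof}

\section{Aperiodic geodesics}\label{sec:aper}

The aim of this section is to show that a path cannot go around a vertex of $X$ without being visible from that vertex along an aperiodic geodesic.

\begin{prop}\label{prop:sep}
There is an integer $k\ge2$ with the following property. Let $z$ be a vertex of a geodesic $[x,y]$ in $X$, and let $\gamma$ be any path from $x$ to $y$. Then $z$ is joined to some vertex of $\gamma$ by a $k$-aperiodic geodesic.
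\end{prop}

After a translation we may assume that $z=1$, so that $(x|y)=0$. For each vertex $u$ fix a geodesic $[1,u]$, and let $u(s)$ be its vertex at distance $s$ from $1$. Define the \emph{depth} of a subpath $\sigma$ of $\gamma$ by
\[
D(\sigma)=\min\{(u|v)\mid u,v\in\sigma\}.
\]
The case $u=v$ is allowed, so $D(\sigma)\le|u|$ for all $u\in\sigma$. When one edge is added to $\sigma$, the depth decreases by at most $1$.

Put $L=6\delta$. We call $\sigma$ an \emph{arc of level $j$} if $jL\le D(\sigma)<jL+1$. Such an arc is \emph{terminal} if it has a vertex $v$ with $|v|<(j+1)L$. Note that $\gamma$ is an arc of level $0$.

\begin{lem}\label{lem:four}
A non-terminal arc $\sigma$ of level $j$ contains four arcs of level $j+1$ such that $(u|v)<(j+1)L$ whenever $u$ and $v$ belong to different ones.
\end{lem}

\begin{proof}
Put $s=(j+1)L$. All vertices of $\sigma$ are at distance at least $s$ from $1$. Choose a maximal set $\{u_1,\dots,u_m\}$ of vertices of $\sigma$ whose pairwise Gromov products are less than $s-2\delta$. We claim that $m\ge4$.

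By maximality, every vertex $w$ of $\sigma$ can be given a color $i$ such that $(w|u_i)\ge s-2\delta$. Also, adjacent vertices $w,w'$ of $\sigma$ satisfy $(w|w')\ge s-\frac12$. Suppose that $m\le3$, and take $u,v\in\sigma$. Consider the part of $\sigma$ leading from $u$ to $v$. If $u$ has color $i$, pass from $u$ to $u_i$, and from $u_i$ to the last vertex of color $i$ in this part. Unless this vertex is $v$, step to the next vertex and repeat. No color is used twice, so we reach $v$ in at most $8$ moves. The two vertices in each move have Gromov product at least $s-2\delta$. Three rounds of (H2) give $(u|v)\ge s-5\delta$. Hence $D(\sigma)\ge jL+\delta\ge jL+1$, a contradiction.

For $i=1,\dots,4$, let $\sigma_i$ be a maximal subpath of $\sigma$ that contains $u_i$ and has depth at least $s$. It exists because $|u_i|\ge s$. It differs from $\sigma$, and adding an edge makes its depth less than $s$. So $\sigma_i$ is an arc of level $j+1$. Finally, let $u\in\sigma_i$ and $v\in\sigma_l$ with $i\ne l$. If $(u|v)\ge s$, then (H2), applied to the sequence $u_i,u,v,u_l$, gives $(u_i|u_l)\ge s-2\delta$. This contradicts the choice of $u_i$ and $u_l$.
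\end{proof}

We now form a rooted tree of arcs. The root is $\gamma$. A terminal node has no children, and a non-terminal node has the four children provided by Lemma~\ref{lem:four}. The tree is finite, because the depth of a subpath is at most $\max_{u\in\gamma}|u|$.

In each node $\sigma$ of level $j$ choose a vertex $u_\sigma$, and call $c_\sigma=u_\sigma(jL)$ the \emph{center} of $\sigma$. By (H3),
\begin{equation}\label{eq:center}
d\bigl(v(jL),c_\sigma\bigr)\le\delta\quad\text{for all } v\in\sigma .
\end{equation}
Distinct nodes $\sigma,\tau$ of level $j$ have distinct centers. Indeed, $c_\sigma=c_\tau$ would imply $(u_\sigma|u_\tau)\ge jL$. On the other hand, Lemma~\ref{lem:four}, applied to the last common ancestor of $\sigma$ and $\tau$, gives $(u_\sigma|u_\tau)<jL$.

Put $R_1=R+\delta$. Let $M$ be an integer with $R_1\le M\le j/2$. A node of level $j$ is called \emph{$M$-periodic} if some line of period at most $M$ passes within $R_1$ of its center and of the centers of its ancestors of levels $j-M$ and $j-2M$.

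\begin{lem}\label{lem:count}
There is a constant $C$, depending only on $G$ and $S$, such that a node of level $j-M$ has at most $CM$ descendants of level $j$ that are $M$-periodic.
\end{lem}

\begin{proof}
Let $c'$ be the center of the given node, and let $c''$ be the center of its ancestor of level $j-2M$. We have $|c'|-|c''|=ML$, and \eqref{eq:center} gives $d(c',c'')\le ML+\delta$. So a fixed geodesic $[c'',c']$ has at most $2ML$ vertices.

Let $\ell$ be a line of period $P\le M$ with vertices $x_0$ and $x_1$ within $R_1$ of $c''$ and $c'$ respectively. Then $d(x_0,x_1)\ge ML-2R_1\ge M\ge P$. Hence the part of $\ell$ from $x_0$ to $x_1$ contains a vertex $y_0$ that is $P$ edges away from $x_0$ along $\ell$. This vertex is within $\nu$ of $[x_0,x_1]$, and therefore within $R+R_1$ of $[c'',c']$. So the number of possible pairs $(x_0,y_0)$ is at most
\[
b(R_1)\cdot 2ML\cdot b(R+R_1).
\]

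The line $\ell$ is the union of the translates of its subpath from $x_0$ to $y_0$ by the powers of $y_0x_0^{-1}$. That subpath is within Hausdorff distance $\nu$ of $[x_0,y_0]$. Thus any two lines giving the same pair lie in the $2\nu$-neighborhoods of each other. For each pair that occurs, fix one such line $\ell_0$. Put $R_2=R_1+2\nu$. The center $c$ of an $M$-periodic descendant of level $j$ satisfies $|c|=jL$ and is within $R_2$ of one of the lines $\ell_0$.

It remains to bound the number of such vertices $c$ for a given $\ell_0$. Let $W$ be the set of vertices $w\in\ell_0$ with $jL-R_2\le|w|\le jL+R_2$. Suppose that $W$ is non-empty. By Lemma~\ref{lem:qg}, the line has a first vertex $w_1$ and a last vertex $w_2$ in $W$. Each $w\in W$ is within $\nu$ of $[w_1,w_2]$. By (H1), it is within $\nu+\delta$ of a vertex $w'$ of $[1,w_i]$, where $i=1$ or $2$. Then
\[
d(w',w_i)=|w_i|-|w'|\le 2R_2+\nu+\delta .
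\]
Hence $W$ lies in two balls of radius $R_3=2R_2+2\nu+2\delta$, and there are at most $2b(R_2+R_3)$ possibilities for $c$. A node of level $j$ is determined by its center, so we may take $C=4L\,b(R_1)\,b(R+R_1)\,b(R_2+R_3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Choose an integer $M_0\ge R_1$ such that
\begin{equation}\label{eq:M0}
\sum_{M\ge M_0}CM\,2^{1-M}\le2,
\end{equation}
and put $k=(2M_0+1)L$. These numbers do not depend on $x,y,z$ or $\gamma$. Call a node \emph{good} if neither it nor any of its ancestors is $M$-periodic for any $M\ge M_0$.

Let us show that some good node is terminal. Assume the contrary, and let $a_j$ be the number of good nodes of level $j$. Then $a_0=1$, and every good node has four children. If such a child is not good, it is $M$-periodic for some $M\ge M_0$, while all its ancestors are good. By Lemma~\ref{lem:count},
\[
a_j\ge 4a_{j-1}-\sum_{M_0\le M\le j/2}CM\,a_{j-M}.
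\]
Suppose that $a_i\ge2a_{i-1}$ for $1\le i<j$. Then $a_{j-M}\le2^{1-M}a_{j-1}$, and \eqref{eq:M0} gives $a_j\ge2a_{j-1}$. By induction $a_j\ge2^j$ for all $j$, which is impossible in a finite tree.

Let $\sigma$ be a good terminal node, let $j$ be its level, and choose $v\in\sigma$ with $|v|<(j+1)L$. We claim that $[1,v]$ is $k$-aperiodic. Otherwise there are integers $0\le s<s'\le|v|$ and a line $\ell$ of period $P$ such that $s'-s\ge kP$ and the part of $[1,v]$ between $v(s)$ and $v(s')$ is within $R$ of $\ell$. Put $M=M_0P$ and $i=\lfloor s'/L\rfloor$. Then $i\le j$ and
\[
(i-2M)L>s'-(2M_0P+1)L\ge s'-kP\ge s .
\]
Therefore the vertices $v(iL)$, $v((i-M)L)$ and $v((i-2M)L)$ are within $R$ of $\ell$. The vertex $v$ belongs to all ancestors of $\sigma$. By \eqref{eq:center}, the node of level $i$ on the branch from the root to $\sigma$ is $M$-periodic. This contradicts the goodness of $\sigma$.
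\end{proof}

From now on $k$ is the constant of Proposition~\ref{prop:sep}. Let $\A$ be the set of elements of $G$ that are represented by at least one $k$-aperiodic geodesic. It is symmetric and contains $S\cup\{1\}$. We shall also need the fact that a bounded product of such elements cannot contain a very high power.

\begin{lem}\label{lem:product}
For every $m\ge1$ there is $t$ such that if some geodesic from $1$ to $g$ contains a $t$-th power, then $|g|_{\A}>m$.
\end{lem}

\begin{proof}
Put $t=m(k+2R+4m\delta+4\delta+3)$. Suppose that $g$ is a product of $m$ elements of $\A$. Then the given geodesic is a side of a geodesic polygon whose other $m$ sides are $k$-aperiodic. It has at least $tP+1$ vertices within $R$ of a line $\ell$ of period $P$, and each of them is within $m\delta$ of another side. By the pigeonhole principle, two of them, at distance at least $tP/m-1$ from each other, are within $m\delta$ of the same side. This side has two vertices within $R+m\delta$ of $\ell$ whose distance is at least $tP/m-1-2m\delta$. By Lemma~\ref{lem:near}, it has a subpath in the $R$-neighborhood of $\ell$ of length at least
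\[
tP/m-(2R+4m\delta+4\delta+3)\ge kP .
\]
This contradicts its $k$-aperiodicity.
\end{proof}

\section{Groups acting on quasi-trees}\label{sec:qt}

This section does not depend on the previous ones. Let $Q$ be a connected graph, not necessarily locally finite, with metric $d_Q$, and let $\Delta\ge0$ be an integer. We say that $Q$ has \emph{bottleneck constant} $\Delta$ if for every geodesic $[x,y]$ in $Q$ and every vertex $z$ on it, each path from $x$ to $y$ meets the closed ball of radius $\Delta$ about $z$. Such a graph is a quasi-tree \cite[Theorem 4.6]{Man}.

\begin{prop}\label{prop:free}
Let a countable group $N$ act on a connected graph $Q$ with bottleneck constant $\Delta$. Suppose that
\begin{equation}\label{eq:disp}
d_Q(x,gx)>4\Delta+2\quad\text{for all vertices $x$ and all $g\in N\setminus\{1\}$}.
\end{equation}
Then $N$ is free.
\end{prop}

We keep these assumptions until the end of the section. Let $H\le N$, let $z$ be a vertex, and let $B$ be the closed ball of radius $\Delta$ about $z$. The translates $hB$, $h\in H$, span connected subgraphs. By \eqref{eq:disp} they are pairwise disjoint, and no edge joins two of them. A vertex lying outside all of them will be called \emph{ordinary}.

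\begin{lem}\label{lem:tree}
The group $H$ acts without inversions on a tree $T=T(H,z)$ with trivial edge stabilizers, and there is an equivariant $1$-Lipschitz map $\pi$ from the vertices of $Q$ to the vertices of $T$ such that:
\begin{itemize}
\item[(a)] $\pi(B)$ is a single vertex, and its stabilizer is trivial;
\item[(b)] adjacent ordinary vertices have the same image;
\item[(c)] if $x,y$ are ordinary and every path from $x$ to $y$ meets $B$, then $\pi(z)$ lies strictly between $\pi(x)$ and $\pi(y)$.
\end{itemize}
\end{lem}

\begin{proof}
Contract each translate $hB$ to a vertex, and discard loops and repeated edges. We obtain a connected graph $Q'$, and $H$ acts freely on its vertices. Consider the bipartite graph whose vertices are the vertices and the blocks of $Q'$, with each vertex joined to the blocks containing it. (A block is a maximal $2$-connected subgraph or a bridge.) This graph is a tree. A vertex of $Q'$ that separates two other vertices in $Q'$ lies between them in the tree. The stabilizer of an edge of the tree fixes a vertex of $Q'$, so it is trivial.

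Let $T$ be obtained from this tree by collapsing all edges incident to ordinary vertices, and let $\pi$ be the natural map. No edge at a contracted ball is collapsed, which gives (a). Adjacent vertices of $Q'$ lie in a common block, which gives (b) and the Lipschitz property. Finally, a path in $Q'$ avoiding the vertex $B$ lifts to a path in $Q$ avoiding the ball $B$, because the other translates are connected. So in the situation of (c) the vertex $B$ separates $x$ from $y$ in $Q'$, and (c) follows.
\end{proof}

Recall that a group acting on a tree without inversions and with trivial edge stabilizers is the free product of a free group and of some vertex stabilizers, one from each orbit. In particular, every vertex stabilizer is a free factor \cite{Ser}.

\begin{lem}\label{lem:hyp}
For every non-trivial subgroup $H\le N$ there is a vertex $z$ such that some element of $H$ fixes no vertex of $T(H,z)$.
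\end{lem}

\begin{proof}
Choose a vertex $x$ and an element $h\in H\setminus\{1\}$ for which $m=d_Q(x,hx)$ is minimal. By \eqref{eq:disp} we have $(m-1)/2>\Delta$. On a geodesic from $x$ to $hx$, take a vertex $z$ whose distances to both endpoints lie between $(m-1)/2$ and $(m+1)/2$.

If $g\in H\setminus\{1\}$, then $d_Q(z,gz)\ge m$, so $gB$ misses this geodesic. Thus the geodesic starts and ends at ordinary vertices, passes through $B$ once, and meets no other translate of $B$. By Lemma~\ref{lem:tree} and the bottleneck property, $\pi(x)$ and $h\pi(x)$ are at distance $2$ in $T(H,z)$, and $\pi(z)$ is their midpoint. If $h$ had a fixed vertex, it would fix this midpoint. That is excluded by Lemma~\ref{lem:tree}(a).
\end{proof}

It follows that every non-trivial finitely generated subgroup of $N$ is either infinite cyclic or a non-trivial free product. By Grushko's theorem and induction on the rank, \emph{all finitely generated subgroups of $N$ are free}.

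To pass to $N$ itself we need an analogue of Takahasi's finiteness theorem \cite{Tak}. Let $H\le K\le N$ be finitely generated. We say that $K$ is \emph{algebraic over $H$} if $H$ is not contained in a proper free factor of $K$.

\begin{lem}\label{lem:alg}
For every finitely generated $H\le N$, only finitely many finitely generated subgroups of $N$ are algebraic over $H$.
\end{lem}

\begin{proof}
Fix a vertex $o$ and a finite generating set of $H$. Choose a finite connected subgraph $F$ of $Q$ containing $o$ and its images under these generators. Then $HF$ is connected. Put
\[
E=\{g\in N\mid d_Q(F,gF)\le2\Delta+1\}.
\]
For any two vertices $x,y$, condition \eqref{eq:disp} shows that at most one $g\in N$ satisfies $d_Q(x,gy)\le2\Delta+1$. Hence $E$ is finite. It suffices to prove that every $K$ algebraic over $H$ is generated by $K\cap E$.

Let $g\in K\setminus\{1\}$, and let $z$ be a vertex of a geodesic $[o,go]$. We claim that $d_Q(z,KF)\le\Delta$. If not, apply Lemma~\ref{lem:tree} to $K$ and $z$. All vertices of $KF$ are ordinary. Since $HF$ is connected, $\pi$ is constant on it, and so $H$ fixes $\pi(o)$. The stabilizer of $\pi(o)$ in $K$ is a free factor containing $H$, so it equals $K$. Thus $\pi(go)=\pi(o)$. This contradicts Lemma~\ref{lem:tree}(c) and the bottleneck property, and the claim is proved.

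Let $z_0=o,z_1,\dots,z_r=go$ be the vertices of the geodesic. By the claim, we can choose $g_i\in K$ with $d_Q(z_i,g_iF)\le\Delta$, where $g_0=1$ and $g_r=g$. Then $g_{i-1}^{-1}g_i\in K\cap E$ for $i=1,\dots,r$, and $g$ is the product of these elements.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Let $H\le N$ be finitely generated. By Lemma~\ref{lem:alg}, there is a maximal subgroup $\widehat H$ among the finitely generated subgroups algebraic over $H$. We show that $\widehat H$ is a free factor of every finitely generated subgroup $K\le N$ containing it.

Let $K_0$ be a free factor of $K$ that contains $\widehat H$ and has the least possible rank. Suppose that $H$ lies in a free factor $K_1$ of $K_0$. By the Kurosh subgroup theorem, $K_1\cap\widehat H$ is a free factor of $\widehat H$. It contains $H$, so it equals $\widehat H$. Hence $\widehat H\le K_1$, and $K_1=K_0$ by the choice of $K_0$. Thus $K_0$ is algebraic over $H$, and maximality gives $K_0=\widehat H$.

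Now enumerate $N=\{g_1,g_2,\dots\}$. Put $H_0=\{1\}$, and let $H_i$ be obtained from $\langle H_{i-1},g_i\rangle$ by the operation $H\mapsto\widehat H$. Each $H_i$ is free, and $H_{i-1}$ is a free factor of $H_i$. So we can choose bases of these groups, each containing the previous one. Their union is a basis of $N=\bigcup_iH_i$.
\end{proof}

\section{Freeness of power subgroups}

We return to the hyperbolic group $G$ and to the set $\A$ defined in Section~\ref{sec:aper}. Let $Q$ be the Cayley graph of $G$ with respect to $\A$. It has the same vertices as $X$, and every path in $X$ is also a path in $Q$.

\begin{lem}\label{lem:bottle}
The graph $Q$ has bottleneck constant $6$.
\end{lem}

\begin{proof}
Fix vertices $x,y$ and a geodesic $p$ from $x$ to $y$ in $X$. We first show that
\begin{equation}\label{eq:two}
d_Q(u,\eta)\le2\quad\text{for every vertex $u\in p$ and every path $\eta$ from $x$ to $y$ in $Q$}.
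\end{equation}
Replace each edge of $\eta$ by a $k$-aperiodic geodesic of $X$ with the same endpoints. This gives a path $\gamma$ in $X$. Subpaths of $k$-aperiodic geodesics are $k$-aperiodic, so each vertex of $\gamma$ is within $d_Q$-distance $1$ of $\eta$. By Proposition~\ref{prop:sep}, $u$ is within $d_Q$-distance $1$ of $\gamma$. This proves \eqref{eq:two}.

In the rest of the proof all distances are measured in $Q$. Let $\xi$ be a geodesic from $x$ to $y$ in $Q$. A vertex $z\in\xi$ divides it into an initial part $\xi^-$ and a final part $\xi^+$. Let $u$ be the last vertex of $p$ that is within $2$ of $\xi^-$. Let $u'$ be the next vertex of $p$, or put $u'=y$ if $u=y$. By \eqref{eq:two}, $u'$ is within $2$ of $\xi^+$. Choose $a\in\xi^-$ within $2$ of $u$, and $a'\in\xi^+$ within $2$ of $u'$. Then
\[
d_Q(a,z)+d_Q(z,a')=d_Q(a,a')\le5 .
\]
So $z$ is within $2$ of $a$ or of $a'$, and hence within $4$ of $p$. By \eqref{eq:two}, every path from $x$ to $y$ in $Q$ passes within $6$ of $z$.
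\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $t$ be given by Lemma~\ref{lem:product} for $m=26$, and let $N$ be as in the theorem. For $x\in G$ and $g\in N\setminus\{1\}$, the element $x^{-1}gx$ is again a non-trivial element of $N$. Therefore
\[
d_Q(x,gx)=|x^{-1}gx|_{\A}>26=4\cdot6+2 .
\]
By Lemma~\ref{lem:bottle} and Proposition~\ref{prop:free}, the group $N$ is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t$ be the integer from Theorem~\ref{thm:crit}. By Lemma~\ref{lem:powers}, the normal subgroup $G^n$ satisfies the hypothesis of that theorem for every sufficiently large admissible $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qt}]
Part (a) follows from Lemma~\ref{lem:bottle} and Manning's criterion. For (b), fix $n$ as in the proof of Theorem~\ref{thm:main}. Then the action of $N=G^n$ on $Q$ satisfies \eqref{eq:disp} with $\Delta=6$. Let $g\in G$ have infinite order, and apply Lemma~\ref{lem:hyp} to $H=\langle g^n\rangle$. Some power of $g^n$ has no fixed vertex in the resulting tree, so $g^n$ has none either. Hence $g^n$ translates an axis in this tree by at least $1$. The map $\pi$ is equivariant and $1$-Lipschitz, so $|g^{nj}|_{\A}\ge j$ for all $j\ge1$. Thus (b) holds with $\varepsilon=1/n$.
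\end{proof}

\end{document}
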